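# Approximation to every point in the plane by the orbits of a generic lattice

Claude

*Autonomous unpublished manuscript*

## 1. Introduction and results

Let $\Gamma$ be a cocompact lattice in $G=\mathrm{SL}(2,\mathbf R)$, acting linearly on $\mathbf R^2$. By Hedlund's theorem [8], the orbit of every non-zero vector $\mathbf x$ is dense. We ask how large $\gamma\in\Gamma$ must be in order to bring $\gamma\mathbf x$ close to a given point $\mathbf y$. Points of the plane and matrices are measured by the supremum norm.

The model is Minkowski's theorem on inhomogeneous approximation, which gives the exponent predicted by counting, for every irrational number and every target. For a lattice orbit, counting predicts the exponent $1/2$, since about $T$ points $\gamma\mathbf x$ with $|\gamma|\le T$ fall in a fixed annulus. For $\mathrm{SL}(2,\mathbf Z)$, Laurent and Nogueira [10] obtained the exponent $1/3$ for every dense orbit and every target, and $1/2$ for targets of rational slope. They raised the question of other lattices. We show that generic lattices of large covolume come arbitrarily close to $1/2$, with no exceptional pair $(\mathbf x,\mathbf y)$.

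A *lattice of genus $g$* is the inverse image in $G$ of a Fuchsian group uniformizing a closed surface of genus $g$. The words "almost every lattice" refer to the Lebesgue measure class on Teichmüller space.

**Theorem 1.** *Almost every lattice $\Gamma$ of genus $g$ has the following property. Let $\mu<\frac12-14g^{-1/3}$ and let $\mathcal K\subset\mathbf R^2\setminus\{\mathbf 0\}$ be compact. For every sufficiently large $T$ and all $\mathbf x,\mathbf y\in\mathcal K$, there is $\gamma\in\Gamma$ such that*
$$|\gamma|\le T\quad\text{and}\quad|\gamma\mathbf x-\mathbf y|\le T^{-\mu}.\tag{1.1}$$

To compare with earlier work, we use the exponents of [10].

**Definition.** Let $\mu(\mathbf x,\mathbf y)$ be the supremum of the $\mu$ for which $|\gamma\mathbf x-\mathbf y|\le|\gamma|^{-\mu}$ has infinitely many solutions in $\Gamma$. Let $\hat\mu(\mathbf x,\mathbf y)$ be the supremum of the $\mu$ for which (1.1) is soluble for all large $T$.

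For the lattices of Theorem 1, we have
$$\min\big(\mu(\mathbf x,\mathbf y),\hat\mu(\mathbf x,\mathbf y)\big)\ge\tfrac12-14g^{-1/3}\qquad\text{for all }\mathbf x,\mathbf y\ne\mathbf 0.\tag{1.2}$$
The number $1/2$ cannot be increased, because $\mu(\mathbf x,\mathbf y)\le1/2$ for almost all $\mathbf y$ [11].

Earlier lower bounds for cocompact lattices involve the spectral gap. Suppose that the first positive Laplace eigenvalue is at least $\frac14-\vartheta^2$, where $0\le\vartheta<\frac12$. The work of Maucourant and Weiss [15] gives $\hat\mu\ge(1-2\vartheta)/144$ for all pairs. Building on Ghosh, Gorodnik and Nevo [6], Kelmer [9] obtained $(1-2\vartheta)/3$ for each $\mathbf y$ and almost all $\mathbf x$, and $(1-2\vartheta)/5$ for almost all $\mathbf x$ and all $\mathbf y$. The bound (1.2) does not depend on $\vartheta$.

Theorem 1 is equivalent to a statement on the horocycle flow, which is right multiplication by $U(t)=\begin{pmatrix}1&t\\0&1\end{pmatrix}$ on $\Gamma\backslash G$. In that form it extends to unipotent flows which are not horospherical.

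**Definition.** The *density exponent* $\kappa(Y)$ of a smooth flow on a compact Riemannian manifold $Y$ is the infimum of the $\kappa>0$ such that, for all small $\varepsilon$, every orbit segment of duration $\varepsilon^{-\kappa}$ is $\varepsilon$-dense in $Y$.

A segment of duration $T\ge 1$ is covered by $O(T/\varepsilon)$ balls of radius $\varepsilon$. Hence $\kappa(Y)\ge\dim Y-1$.

**Theorem 2.** *Let $r\ge1$ and let $g$ be large in terms of $r$. For almost every $r$-tuple of lattices of genus $g$, the flow $(U(t),\dots,U(t))$ satisfies*
$$3r-1\le\kappa\big(\Gamma_1\backslash G\times\cdots\times\Gamma_r\backslash G\big)\le3r-1+O_r(g^{-1/3}).$$

By Ratner's theorem [17], this flow is minimal when no two of the $\Gamma_i$ are commensurable up to conjugation. For arithmetic lattices, polynomial rates are due to Lindenstrauss, Mohammadi and Wang [12, 13] when $r=2$; see [14] for more factors. Those rates are not claimed to be sharp. Theorem 2 gives an asymptotically optimal rate for every orbit. Some tuples must be excluded, as the case $\Gamma_1=\Gamma_2$ shows. We deduce Theorem 2 from a more general statement.

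**Theorem 3.** *Let $\phi_t$ be a smooth flow on a compact manifold $Y$, with Lipschitz constant $O(1+t^2)$. Suppose that $\dim Y\le s$ and $\kappa(Y)\le s$. If $g$ is large in terms of $s$, then for almost every lattice $\Gamma$ of genus $g$ the product flow satisfies*
$$\kappa(Y\times\Gamma\backslash G)\le\kappa(Y)+3+O(g^{-1/3}).$$

For instance, take $Y=\mathbf R/\mathbf Z$. Then the first $T$ iterates of any point under $U(1)$ are $T^{-1/3+O(g^{-1/3})}$-dense, and $1/3$ cannot be increased.

Our method does not reach the exact exponent $1/2$ in a fixed genus. It says nothing about a specified lattice such as $\mathrm{SL}(2,\mathbf Z)$. We have not optimized the constant $14$.

The paper is arranged as follows. Section 2 relates the plane to the horocycle flow. As in [10], our approximants are products of three matrices, and the outer two are adapted to $\mathbf x$ and $\mathbf y$. The middle factor, which is unipotent in [10], is here a long word. Sections 3 and 4 construct words whose lengths have a prescribed drift when the lattice is deformed. In Section 5, this drift gives nearly square-root cancellation in exponential sums over the gradients of the lengths. In Section 6, a high moment over Teichmüller space shows that the lengths themselves are very finely spread. Section 7 proves Theorem 1, and Section 8 treats products.

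The argument of Section 5 is inspired by the transfer operator estimates of Dolgopyat [4] and Tsujii [18]. Its phases are derivatives of lengths, which are closely related to Margulis invariants [7]. Averaging over parameters in each frequency band belongs to the transversality method, as in [16]. Tsujii [19] used generic perturbations to improve error terms for expanding semiflows.

The symbols $\ll$, $\asymp$ and $O$ have their usual meaning, and $e(x)=e^{2\pi ix}$. We fix a left invariant Riemannian metric on $G$ and use the Euclidean norm on parameter spaces.

## 2. Orbits and horocycles

**Lemma 1.** *Let $\Gamma$ be cocompact. Then $\kappa(\Gamma\backslash G)$ is finite. It is the infimum of the $\kappa>0$ such that*
$$|\gamma|\ll\varepsilon^{-\kappa},\qquad|\gamma\mathbf x-\mathbf y|\le\varepsilon\tag{2.1}$$
*is soluble in $\Gamma$ for all small $\varepsilon$, uniformly for $\mathbf x,\mathbf y$ in compact subsets of $\mathbf R^2\setminus\{\mathbf 0\}$. The same holds for the right action on row vectors.*

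**Proof.** Burger [2] proved that the average of a smooth function over any horocycle segment of duration $T$ differs from its mean by $O(T^{-c})$ times its Sobolev norm of order three, for some $c=c(\Gamma)>0$. Applying this to bump functions shows that $\kappa(\Gamma\backslash G)$ is finite.

Let $\mathbf x,\mathbf y$ be the first columns of bounded matrices $h,h'\in G$. The relation $\gamma\mathbf x=\mathbf y+O(\varepsilon)$ is equivalent to $\gamma hU(t)=h'(I+O(\varepsilon))$ for some $t$, and then $|\gamma|\asymp1+|t|$. This proves the second assertion. Rotation by a right angle turns the action of $\gamma$ on rows into that of $\gamma^{-1}$ on columns, and $|\gamma^{-1}|=|\gamma|$. ∎

## 3. Deformation of a lattice

Put $A(d)=\mathrm{diag}(1/d,d)$ and let $U^-(y)$ be the transpose of $U(y)$. A matrix $w\in G$ with lower right entry $d_w>0$ can be written uniquely as
$$w=U(x_w)A(d_w)U^-(y_w).$$
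We set $\ell_w=\log d_w$. The associated Möbius map is
$$w(z)=x_w+d_w^{-2}\zeta_w(z),\qquad\text{where}\quad\zeta_w(z)=\frac z{1+y_wz}.\tag{3.1}$$
Direct multiplication gives
$$d_{vw}=d_vd_w(1+y_vx_w),\qquad x_{vw}=v(x_w),\qquad y_{vw}=y_w+\frac{y_v}{d_w^2(1+y_vx_w)},\tag{3.2}$$
and
$$v^{-1}w=U^-(-y_v)\begin{pmatrix}d_v/d_w&d_vd_w(x_w-x_v)\\0&d_w/d_v\end{pmatrix}U^-(y_w).\tag{3.3}$$

Let $D=6g-6$. Near a point $m_0$ of Teichmüller space, we use analytic coordinates $m\in\mathbf R^D$. The lattices $\Gamma_m$ are then faithful images of one group $\Pi$, under maps $\gamma\mapsto\gamma(m)$ which extend holomorphically to a complex neighbourhood of $m_0$. We often omit $m$, and $\nabla$ denotes the gradient in $m$.

For $m$ in a small ball, the marked surfaces are uniformly bi-Lipschitz. Thus the $\Gamma_m$ are uniformly cocompact, and for each $C$ only finitely many $\gamma\in\Pi$ satisfy $|\gamma(m)|\le C$ for some $m$ in the ball.

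Finitely many geodesic lengths determine a point of Teichmüller space [5, Chapter 10]. An injective analytic map has full rank outside a null set. We may therefore assume that there are $\gamma_1,\dots,\gamma_D\in\Pi$, of positive trace, such that the gradients at $m_0$ of the logarithms of their larger eigenvalues form a basis
$$\mathbf v_1,\dots,\mathbf v_D$$
of $\mathbf R^D$. It suffices to prove our theorems for almost all $m$ in some neighbourhood of each such $m_0$. All implied constants may depend on $g$ and $m_0$.

**Lemma 2.** *Let $m$ be real and close to $m_0$, let $\gamma\in\Pi$, and put $L=\log(2+|\gamma(m)|)$.*

(i) *There is a constant $c>0$ such that, for complex $m'$ with $|m'-m|\le c/L$,*
$$|\gamma(m')-\gamma(m)|\ll L\,|m'-m|\,|\gamma(m)|.$$

(ii) *If $d_\gamma=|\gamma|$ at $m$, then $|\nabla x_\gamma|\le C_0$ and $|\nabla y_\gamma|\le C_0$ at $m$, for a constant $C_0\ge1$.*

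**Proof.** Mark points at unit spacing on the geodesic from $i$ to $\gamma(m)i$, and choose an orbit point near each. This gives $\gamma=f_1\cdots f_J$ with $J\ll L$. The factors belong to a fixed finite set, and $|f_i\cdots f_j|\asymp e^{(j-i)/2}$ at $m$.

Substitute $f_i(m')=f_i(m)+O(|m'-m|)$ and expand. A term containing $j$ errors has norm at most $C^{j+1}|m'-m|^j|\gamma(m)|$, and there are $\binom Jj$ such terms. Summing over $j\ge1$ proves (i).

Let a dot denote differentiation in a unit direction. Then $\dot\gamma=\sum_iP_iZ_iS_i$, where $P_i=f_1\cdots f_{i-1}$, $S_i=f_i\cdots f_J$, and $Z_i=\dot f_if_i^{-1}$ is bounded. With $\mathbf e=\binom01$, we find
$$|d_\gamma^2\dot x_\gamma|=|\det(\dot\gamma\mathbf e,\gamma\mathbf e)|=\Big|\sum_i\det(Z_iS_i\mathbf e,S_i\mathbf e)\Big|\ll\sum_i|S_i|^2\ll|\gamma|^2.$$
Using rows and the $P_i$ gives the bound for $\dot y_\gamma$. ∎

**Lemma 3.** *Let $K\ge1$. Consider the $\gamma\in\Gamma_m$ with $|x_\gamma|,|y_\gamma|\le1$ and $d_\gamma^2\asymp K$. An interval of length $1/K$ contains $x_\gamma$ for only $O(1)$ of them, and likewise for $y_\gamma$. In particular, there are $O(K)$ such elements.*

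**Proof.** If $|x_\gamma-x_{\gamma'}|\le1/K$, then $\gamma^{-1}\gamma'$ is bounded by (3.3), so it lies in a fixed finite set. Transposition gives the assertion for $y_\gamma$. ∎

## 4. Words with prescribed drift

Call a matrix $w$ *narrow* if $d_w>10$ and $|x_w|,|y_w|<1/10$. By (3.2) and induction, a product $w$ of narrow matrices satisfies $|x_w|,|y_w|\le1/5$ and $|w|=d_w$. For two such products in $\Gamma_m$, formula (3.2) and Lemma 2 give
$$\tfrac{24}{25}\le\frac{d_{vw}}{d_vd_w}\le\tfrac{26}{25},\qquad\nabla\ell_{vw}=\nabla\ell_v+\nabla\ell_w+O(1).\tag{4.1}$$

**Lemma 4.** *Let $M\ge1$ be an integer and let $0<\eta\le1/2$. There are a large number $N$, a vector $\mathbf v_0$, a ball $\mathcal U$ centred at $m_0$, and disjoint sets $\mathcal A(\mathbf k)\subset\Pi$, indexed by $\mathbf k\in\{0,\dots,M\}^D$, such that*
$$N^{1-\eta}\le\#\mathcal A(\mathbf k)\le N.$$
*Call their elements letters. For $m\in\mathcal U$, the words $w=a_1\cdots a_r$ with $a_j\in\mathcal A(\mathbf k_j)$ have the following properties.*

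(i) *The matrix $w$ is a product of narrow matrices, and $N^{(1-\eta)r}\le d_w^2\le N^r$.*

(ii) *With a constant independent of $M$, $\eta$ and $N$,*
$$\nabla\ell_w=r\mathbf v_0+\sum_{j=1}^r\sum_{l=1}^Dk_{j,l}\mathbf v_l+O(r).$$

(iii) *If $w,w'$ begin with different letters, then $|x_w-x_{w'}|\ge1/N$. Different words represent different elements of $\Pi$.*

**Proof.** We first work at $m_0$. The lattice contains $-I$ and acts minimally on the projective line. By compactness, it has a finite subset $F$ such that every non-zero column, and every non-zero row, is moved into the cone $|u_1|<u_2/20$ by some element of $F$. A large matrix $\gamma$ is within $O(1/|\gamma|)$ of a matrix of rank one. Hence some $f\gamma f'$ with $f,f'\in F$ is narrow.

For large $R$, volume comparison now gives $\gg R^2$ narrow elements $c$ with $d_c\asymp R$. By Lemma 3, we can keep a positive proportion of them so that
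$$|x_c-x_{c'}|>d_c^{-2}+d_{c'}^{-2}+R^{-2}\qquad(c\ne c').\tag{4.2}$$
Lemma 2 gives $|\nabla\ell_c|\ll\log R$. We can therefore keep $\gg R^2/(\log R)^D$ of them with $\nabla\ell_c$ within distance $1$ of a single vector $\mathbf v_0$. Split these into $(M+1)^D$ nearly equal classes $\mathcal C(\mathbf k)$.

Next apply the choice of $f,f'$ to the spectral projector of $\gamma_l$ for its larger eigenvalue. We obtain $f_l,f_l'$ and $k_0$ such that $\gamma_{l,k}=f_l\gamma_l^{k_0+k}f_l'$ is narrow for all $k\ge0$, and $\nabla\ell_{\gamma_{l,k}}=k\mathbf v_l+O(1)$. Set
$$\mathcal A(\mathbf k)=\mathcal C(\mathbf k)\,\gamma_{1,k_1}\cdots\gamma_{D,k_D},\qquad N=R^{2+\eta},$$
with $R$ large in terms of $M$ and $\eta$.

Only finitely many narrow matrices are involved. Their stated properties thus persist on a small ball $\mathcal U$, on which their gradients vary by at most $1$. Now (4.1) gives (i) and (ii). A word beginning with the factor $c$ has $|x_w-x_c|\le d_c^{-2}$, so (4.2) gives the first part of (iii). For the second part, cancel the longest common prefix and note that a non-empty word has $d_w>1$. ∎

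From now on, implied constants may depend on these alphabets unless we say otherwise. They never depend on $m$ or on the integer $n$ below.

## 5. An exponential sum

Fix $0<\eta\le1/2$. Apply Lemma 4 with a large integer $M$, and with $\min(\eta,1/M)$ in place of $\eta$. For $1\le j\le n$, put
$$\mathcal A_j=\mathcal A\big(\lfloor M(j/n)\rfloor,\lfloor M(j/n)^2\rfloor,\dots,\lfloor M(j/n)^D\rfloor\big).$$
Let $\mathcal W_j=\mathcal A_1\cdots\mathcal A_j$, $\mathcal W_0=\{I\}$ and $\mathcal W=\mathcal W_n$. The drift thus turns slowly along the word, and is seldom nearly orthogonal to any given direction. Define
$$S(\xi)=\sum_{w\in\mathcal W}e\big(\xi\cdot\nabla\ell_w(m)\big).$$

**Lemma 5.** *If $M$ is large enough, there is $\lambda_0$ such that, for all $m\in\mathcal U$ and all $\xi\in\mathbf R^D$ with $|\xi|\ge\lambda_0$,*
$$|S(\xi)|^2\ll|\xi|^6N^{(1+2\eta)n}.$$

The proof occupies this section. We choose first $M$, then a large integer $\nu$, and then $\lambda_0$. Until the final paragraph, implied constants are independent of $\nu$.

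Write $\xi=\lambda\omega$ with $|\omega|=1$ and $\lambda>0$, and denote differentiation along $\omega$ by a dot. Put
$$H=\lambda\log\lambda,\qquad r_0=\log H/\log N.$$
We may assume that $n\ge\max(M,2r_0)$, since otherwise the trivial bound suffices.

### 5.1. Windows

Regard $Z=(z,z')\in\mathbf C^2$ as a point $z$ moving with velocity $z'$, while $m$ moves with velocity $\omega$. Let $wZ$ be the position and velocity of $w(z)$. Let $L_w(Z)$ be the velocity of $\log(d_w(1+y_wz))$. Then
$$L_w(Z)=\dot\ell_w+\frac{\dot y_wz+y_wz'}{1+y_wz},\qquad L_{vw}(Z)=L_v(wZ)+L_w(Z).\tag{5.1}$$
On the polydisc $\Omega=\{|z|<1/2,\ |z'|<4C_0\}$, formula (3.1) gives
$$wZ=w0+d_w^{-2}\big(\zeta_w(z),\,-2\dot\ell_w\zeta_w(z)+O(1)\big),\qquad w0=(x_w,\dot x_w).\tag{5.2}$$
Since $|\dot\ell_w|\ll\log d_w$, every word of at least $\nu$ letters maps $\Omega$ into $\frac12\Omega$.

A *window at $i$* is a word $s\in\mathcal A_{j+1}\cdots\mathcal A_i$ with $d_s^2\ge H$, none of whose proper suffixes has this property. Thus $d_s^2\asymp H$. For $i\ge2r_0$, each word of $\mathcal W_i$ ends with exactly one window. Define
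$$f_s(Z)=\sum_{u\in\mathcal W_j}e\big(\lambda L_u(sZ)\big),\qquad E_i=\sum_{s\text{ window at }i}\|f_s\|^2,$$
where $\|\cdot\|$ is the supremum over $\Omega$.

By (5.2), the set $s\Omega$ lies within $O(H^{-1}\log H)=O(1/\lambda)$ of the real point $s0$. Hence, for every word $u$,
$$|e(\lambda L_u(sZ))|\ll1\qquad(Z\in\Omega).\tag{5.3}$$
Moreover $S(\xi)=\sum_se(\lambda\dot\ell_s)f_s(0)$, where $s$ runs over the windows at $n$. There are $O(H)$ of these by Lemma 3. It follows that
$$E_i\ll N^{2i},\qquad|S(\xi)|^2\ll HE_n.\tag{5.4}$$

### 5.2. Moving the window

Let $2r_0\le i\le n-\nu$. Write a window at $i+\nu$ as $wb$, where $b$ consists of its last $\nu$ letters. Fix $w$ and put $K=H/d_w^2$. All the corresponding $b$ satisfy $d_b^2\asymp K$, so that $1<K\ll N^\nu$. The windows at $i$ which end with $w$ have the form $aw$, where $a$ is a word with $d_a^2\asymp K$. By (5.1),
$$f_{wb}(Z)=\sum_ae\big(\lambda L_a(wbZ)\big)f_{aw}(bZ).\tag{5.5}$$
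There are $O(K)$ words $a$ and $O(K)$ words $b$. Thus (5.3) gives
$$\sum_b\|f_{wb}\|^2\ll K^2\sum_a\|f_{aw}\|^2.\tag{5.6}$$

Call $i$ *good* if, for every $w$ arising in this way, $|\dot\ell_w|$ is at least the number of letters of $w$. We claim that for good $i$,
$$\sum_b\|f_{wb}\|^2\ll K\sum_a\|f_{aw}\|^2.\tag{5.7}$$

Indeed, we then have $|\dot\ell_w|\asymp\log\lambda$. Therefore $\theta=-2\lambda\dot\ell_w/d_w^2$ satisfies $|\theta|\asymp K$. On the other hand, $\lambda/d_w^2=K/\log\lambda\le1$ when $\lambda_0$ is large. Put
$$\alpha_a=\frac{y_a}{1+y_ax_w},\qquad\beta_b=\zeta_w(x_b).$$
Formulas (5.1) and (5.2) show that on $\Omega$,
$$\lambda L_a(wZ)=\lambda L_a(w0)+\theta\alpha_a\zeta_w(z)+O(1).$$
The first term on the right is real. Consequently
$$e(\lambda L_a(wZ))f_{aw}(Z)=e(\theta\alpha_a\zeta_w(z))\,h_a(Z),$$
where $h_a$ is holomorphic and $\|h_a\|\ll\|f_{aw}\|$. Also $\theta\zeta_w(b(z))=\theta\beta_b+\sigma$ with $|\sigma|\le C$, because $d_b^2\asymp K$.

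By (5.5), each value of $f_{wb}$ is therefore a value of the holomorphic function
$$F_b(\sigma,Z)=\sum_ae(\theta\alpha_a\beta_b)\,e(\alpha_a\sigma)\,h_a(Z)$$
on $\{|\sigma|\le C\}\times\frac12\Omega$. The mean value inequality gives
$$\|f_{wb}\|^2\ll\int_{\{|\sigma|<2C\}\times\Omega}|F_b|^2.$$

By Lemma 3, an interval of length $1/K$ contains $O(1)$ of the $\alpha_a$ and $O(1)$ of the $\beta_b$. All these numbers lie in $[-1,1]$, and $|\theta|\asymp K$. Under these conditions the double large sieve [1] states that
$$\sum_b\Big|\sum_ac_ae(\theta\alpha_a\beta_b)\Big|^2\ll K\sum_a|c_a|^2$$
for arbitrary complex $c_a$. Applying it under the integral proves (5.7).

A window at $i$ has only $O(\nu)$ suffixes $w$ with $H/d_w^2\ll N^\nu$. Summing (5.6) and (5.7) over $w$, we obtain
$$E_{i+\nu}\le C\nu N^\nu E_i\quad(i\text{ good}),\qquad E_{i+\nu}\le C\nu N^{2\nu}E_i\quad(\text{all }i).\tag{5.8}$$

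### 5.3. Most indices are good

In this paragraph and the next, the constants are independent of $M$ and of the alphabets. By Lemma 4 (i), the words $w$ above have $r=r_0(1+O(1/M))$ letters, if $\lambda_0$ is large. Put
$$P(x)=\sum_{l=1}^D(\omega\cdot\mathbf v_l)x^l,\qquad\widetilde P(x)=\frac{\omega\cdot\mathbf v_0}M+\int_0^1P(x-tr_0/n)\,dt.$$
Lemma 4 (ii) gives $\dot\ell_w/r=M\widetilde P(i/n)+O(1)$. Hence an index which is not good satisfies $|\widetilde P(i/n)|\le C/M$.

On polynomials of degree at most $D$, taken modulo constants, the averaging above is a unipotent operator with bounded coefficients. As the $\mathbf v_l$ form a basis, some coefficient of $\widetilde P$ has modulus $\gg1$. By Remez's inequality [3], the set $\{x\in[0,1]:|\widetilde P(x)|\le C/M\}$ has measure $O(M^{-1/D})$. It consists of $O(1)$ intervals. We fix $M$ so that this measure is at most $\eta$. A progression of difference $\nu$ then contains at most $\eta n/\nu+O(1)$ indices which are not good.

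Finally, choose $\nu$ so large that $C\nu\le N^{\eta\nu}$ in (5.8). Start from the least $i\ge2r_0$ with $i\equiv n\pmod\nu$. There $E_i\ll H^4$ by (5.4). Iterating (5.8) gives $E_n\ll H^4N^{(1+2\eta)n}$. Since $H^5\ll\lambda^6$, Lemma 5 follows from (5.4). ∎

## 6. Construction of the middle factor

Theorem 1 is trivial for $g\le28^3$. We assume $g>28^3$, so that
$$k=\lfloor D^{1/3}\rfloor\ge g^{1/3}>28.$$
Apply Lemma 5 with $\eta=k^{-2}$. For large $n$, put
$$X=N^n,\qquad\Lambda=X^{1/k^2},\qquad\rho=\Lambda^{-k-1},\qquad\delta=\Lambda^{-3k}.$$
Then $X/\Lambda\le\#\mathcal W\le X$ and $\Lambda^D\ge X^k$. Every fixed power of $n$ is $o(\Lambda)$.

Cover the ball $\frac12\mathcal U$ by cubes of a grid of side $\rho$. Fix one such cube $Q$, and let $\mathbf g_w$ be the value of $\nabla\ell_w$ at its centre. Thus $|\mathbf g_w|\ll n$. Call $(w_1,\dots,w_{2k})\in\mathcal W^{2k}$ *resonant* if
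$$\Big|\sum_it_i\mathbf g_{w_i}\Big|\le1/\Lambda$$
for some real numbers $t_i$ with $1/2\le|t_i|\le2$.

**Lemma 6.** *There are $O(\Lambda^{11k}X^k)$ resonant tuples. There is a subset $\mathcal C\subset\mathcal W$ with $\#\mathcal C\gg X\Lambda^{-10}$ whose gradients $\mathbf g_w$ are $1/\Lambda$-separated.*

**Proof.** Fix $j\le k$ and numbers $t_1,\dots,t_{2j}$ as above. Take a non-negative Schwartz function which is at least $1$ on the ball of radius $2$, and whose Fourier transform is supported in the unit ball. By Fourier inversion and Lemma 5, the number of $2j$-tuples with $|\sum t_i\mathbf g_{w_i}|\le2/\Lambda$ is
$$\ll\Lambda^{-D}\int_{|\xi|\le\Lambda}\prod_i|S(t_i\xi)|\,d\xi\ll\Lambda^{-D}X^{2j}+(\Lambda^8X)^j\ll(\Lambda^8X)^j.$$
For the first assertion, take $j=k$ and let the $t_i$ run over a grid of mesh $c/(n\Lambda)$.

For the second, take $j=1$ and $t_1=-t_2=1$. There are $O(\Lambda^8X)$ ordered pairs whose gradients are within $2/\Lambda$. Turán's theorem gives a separated set of size $\gg(\#\mathcal W)^2/(\Lambda^8X)$. ∎

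Call a row $\mathbf p$ and a column $\mathbf q$ *admissible* if they lie within $\delta$ of $(0,1)$ and $\binom01$ respectively. Put
$$\varphi_w(m)=\log\big(\mathbf p\,w(m)\,\mathbf q\big).$$
On a complex ball of radius $c/n$ about the centre of $Q$, Lemma 2 shows that $\varphi_w=\ell_w+O(\delta)$ and that $\ell_w$ varies by $O(1)$. Cauchy's estimates give, on the doubled cube $2Q$,
$$\nabla\varphi_w=\mathbf g_w+O(n^2\rho),\qquad|\partial^\alpha\varphi_w|\ll_\alpha n^{|\alpha|}\quad(|\alpha|\ge1).\tag{6.1}$$

Fix a real even Schwartz function $\phi$ such that $\hat\phi=1$ on $[-1,1]$ and $\hat\phi=0$ outside $[-2,2]$. Put $\psi(x)=\phi(x)-\frac12\phi(x/2)$, so that $\hat\psi$ is supported in $1/2\le|t|\le2$. For real $\tau$, set
$$\Sigma_\lambda=\sum_{w\in\mathcal C}\psi\big(\lambda(\varphi_w(m)-\tau)\big).$$

**Lemma 7.** *Let $\Lambda^{k+3}\le\lambda\le X$. Uniformly in $\tau$ and in admissible $\mathbf p,\mathbf q$,*
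$$\rho^{-D}\int_Q\Sigma_\lambda^{2k}\,dm\ll\Lambda^{4k^2}(X/\lambda)^k.$$

**Proof.** Majorize the indicator of $Q$ by a smooth bump supported in $2Q$, and expand the power.

Consider first a tuple which is not resonant. Writing each $\psi$ as a Fourier integral leads to the phases $\lambda\sum t_i\varphi_{w_i}$. Rescale $Q$ to unit size. By (6.1), the derivative of such a phase in some fixed direction is $\gg\lambda\rho/\Lambda$, and all its higher derivatives are $O(\lambda\rho/\Lambda)$. Since $\lambda\rho/\Lambda\ge\Lambda$, repeated integration by parts bounds the contribution by any negative power of $X$.

For a resonant tuple, select gradients $\mathbf g_{w_i}$ one at a time, each at distance at least $1/\Lambda$ from the span of those already selected. Stop when this is impossible or when $k$ have been selected. Let $r$ be their number.

The selected vectors span a parallelepiped of volume at least $\Lambda^{-r}$. Their matrix therefore has least singular value $\gg(n\Lambda)^{-r}$, which is much larger than $n^2\rho$. Slice $2Q$ by $r$-planes parallel to their span. By (6.1), the $r$ selected functions $\varphi_{w_i}$ map each slice injectively, with Jacobian $\gg\Lambda^{-r}$. Since $\psi$ is bounded and integrable, the tuple contributes
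$$\ll\big(\Lambda/(\rho\lambda)\big)^r=(\Lambda^{k+2}/\lambda)^r.\tag{6.2}$$

By Lemma 6, the resonant tuples with $r=k$ contribute $\ll\Lambda^{k^2+13k}(X/\lambda)^k$ in total.

If $r<k$, every unselected gradient lies within $1/\Lambda$ of the span of the selected ones. By separation, each has $O((n\Lambda)^r)$ possible values. The number of such tuples is thus $\ll X^r(n\Lambda)^{r(2k-r)}\le X^r(n\Lambda)^{k^2}$. By (6.2), they contribute $\ll n^{k^2}\Lambda^{2k^2+2k}(X/\lambda)^r$. Both totals are within the stated bound. ∎

**Lemma 8.** *For almost every $m\in\frac12\mathcal U$ and every large $n$, there is $R$ with $1\le R\ll X^{1/2}$ such that the following holds. For all admissible $\mathbf p,\mathbf q$, some $w\in\Gamma_m$ satisfies*
$$|w|\ll R,\qquad\mathbf p\,w\,\mathbf q=R\big(1+O(X^{-1+19/k})\big).$$

**Proof.** By Lemma 7 and Markov's inequality, the bound
$$|\Sigma_\lambda|\ll\Lambda^{8k}(X/\lambda)^{1/2}\tag{6.3}$$
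holds outside a proportion $O(\Lambda^{-12k^2})=O(X^{-12})$ of $Q$. Impose it for all powers of two $\lambda$ in the range of Lemma 7, and for $(\mathbf p,\mathbf q,\tau)$ in a net of mesh $X^{-2}$, where $\mathbf p,\mathbf q$ are admissible and $0\le\tau\le\log X$. This makes $O(nX^{10})$ conditions.

The sum $\Sigma_\lambda$ has Lipschitz constant $O(X^2)$ in these five variables, so (6.3) extends from the net to all their values. We have removed a proportion $O(1/X)$ of each cube. By the Borel–Cantelli lemma, almost every $m$ is removed for only finitely many $n$.

Fix such an $m$ and a large $n$. Let $\mathcal C$ be the set attached to the cube containing $m$, and put
$$\Phi_\lambda=\sum_{w\in\mathcal C}\lambda\,\phi\big(\lambda(\varphi_w(m)-\tau)\big).$$
Then $\Phi_\lambda-\Phi_{\lambda/2}=\lambda\Sigma_\lambda$. Let $\lambda_1$ and $\lambda_2$ be the least powers of two above $\Lambda^{k+3}$ and $X\Lambda^{-18k}$ respectively. Summing (6.3) gives
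$$|\Phi_{\lambda_2}-\Phi_{\lambda_1}|\ll\Lambda^{8k}(X\lambda_2)^{1/2}\ll X\Lambda^{-k}=o(\#\mathcal C/n).\tag{6.4}$$

Take first $\mathbf p=(0,1)$ and $\mathbf q=\binom01$. Then $\varphi_w=\ell_w$ lies between $\frac14\log X$ and $\frac12\log X$. The integral of $\Phi_{\lambda_1}$ over $0\le\tau\le\log X$ is therefore $(1+o(1))\#\mathcal C$. We fix $\tau$ in this range with $\Phi_{\lambda_1}\gg\#\mathcal C/n$.

Passing to any other admissible pair changes $\Phi_{\lambda_1}$ by $O(\lambda_1^2\delta\,\#\mathcal C)=o(\#\mathcal C/n)$. By (6.4), we have $\Phi_{\lambda_2}\gg\#\mathcal C/n$ for every admissible pair. Since $\phi$ decreases rapidly, some $w\in\mathcal C$ satisfies
$$|\varphi_w(m)-\tau|\le\Lambda^k/\lambda_2\le X^{-1+19/k}.$$
Take $R=e^\tau$. Then $R\asymp\mathbf p\,w\,\mathbf q\asymp|w|\le X^{1/2}$. ∎

## 7. Proof of Theorem 1

Let $\Gamma=\Gamma_m$ satisfy Lemma 8. Put $\kappa=\kappa(\Gamma\backslash G)$, which is finite by Lemma 1, and let $\kappa'>\kappa$. We use approximation at the coarse scale $\delta=X^{-3/k}$ to obtain approximation at the scale $\varepsilon=X^{-1+19/k}$. Set
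$$B=\delta^{-\kappa'},\qquad S'=(B/\varepsilon)^{1/2},\qquad S=RS'.$$

Let $\mathbf x,\mathbf y\in\mathcal K$ be the second columns of bounded matrices $h,h'\in G$. By cocompactness, some left $\Gamma$-translate of $hA(S)$ is bounded. By Lemma 1, a further element of norm $O(B)$ makes its second column admissible. Thus there is $\gamma'\in\Gamma$ such that
$$\gamma'hA(S)=V,\qquad|V|\ll B,$$
and the second column $\mathbf q$ of $V$ is admissible. In particular, $\gamma'\mathbf x=\mathbf q/S$ and $|\gamma'|\ll BS$.

The same argument on the right gives $\gamma''\in\Gamma$ such that
$$A(1/S')h'^{-1}\gamma''=V',\qquad|V'|\ll B,$$
and the second row $\mathbf p$ of $V'$ is admissible. Here $|\gamma''|\ll BS'$.

Take $w$ from Lemma 8 and put $\gamma=\gamma''w\gamma'$. Then
$$h'^{-1}\gamma\mathbf x=\frac1SA(S')V'w\,\mathbf q=\begin{pmatrix}O(BR/(SS'))\\ \mathbf p\,w\,\mathbf q/R\end{pmatrix}=\binom01+O(\varepsilon).$$
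Hence
$$|\gamma\mathbf x-\mathbf y|\ll X^{-1+19/k},\qquad|\gamma|\ll B^2SS'R=B^3R^2/\varepsilon\ll X^{2+9\kappa'/k}.$$

Consecutive values of $X$ have ratio $N$, so these bounds cover all small scales. Applying Lemma 1 and letting $\kappa'$ tend to $\kappa$, we get $(1-19/k)\kappa\le2+9\kappa/k$. Since $\kappa$ is finite, this means that
$$\frac1{\kappa(\Gamma\backslash G)}\ge\frac12-\frac{14}k\ge\frac12-14g^{-1/3}.\tag{7.1}$$
Theorem 1 now follows from Lemma 1. ∎

To obtain the bound for $\mu(\mathbf x,\mathbf y)$ in (1.2), apply (1.1) with $\mu>0$ to a target at distance $2T^{-\mu}$ from $\mathbf y$. This gives $0<|\gamma\mathbf x-\mathbf y|\le3T^{-\mu}$, and hence infinitely many different $\gamma$.

## 8. Products of flows

We now prove Theorem 3. Put $\beta=g^{-1/3}$. By (7.1), we can fix $\kappa_1=2+O(\beta)\le3$ such that $\kappa(\Gamma_m\backslash G)<\kappa_1$ for almost all $m$. Let $\varepsilon$ run through the small negative powers of two, and set
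$$\Delta=\varepsilon^{-\kappa(Y)-\beta},\qquad T=\Delta\,\varepsilon^{-1-\kappa_1-2\beta}\le\varepsilon^{-s-7}.$$
It suffices to show that, for almost all $m$ and all small $\varepsilon$, every orbit segment $|t|\le CT$ of the product flow is $O(\varepsilon)$-dense.

Theorem 1 supplies many times at which a horocycle visits its target. These times move when $m$ varies. We show that they very rarely all avoid the visiting times in $Y$.

### 8.1. Visiting times

Apply Lemma 4 with $M$ large and with $\eta$ small in terms of $\beta$ and $s$. Renumber the basis so that $\mathbf v_0$ has its largest coordinate, in modulus, on $\mathbf v_D$. There is then a linear map $\pi:\mathbf R^D\to\mathbf R^{D-1}$ with
$$\pi(\mathbf v_0)=0,\qquad\pi(\mathbf v_l)=\mathbf e_l\quad(l<D),$$
whose norm is bounded independently of the alphabets. Here the $\mathbf e_l$ are standard basis vectors.

Let $n$ be the largest integer with $N^{n+\lceil\sqrt n\rceil}\le T\varepsilon^{\kappa_1}$, so that $n\asymp\log(1/\varepsilon)$. Put $J=3g-4$ and note that $2J<D$. For $1\le j\le J$, fix letters $b_j\in\mathcal A(M\mathbf e_j)$ and $c_j\in\mathcal A(M\mathbf e_{J+j})$. With a large constant integer $\nu$, define
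$$u_j=b_1^\nu\cdots b_j^\nu,\qquad\mathcal V_j=u_j\,c_j^\nu\,\mathcal A(M\mathbf e_{J+j})^n\,c_j^{\lceil\sqrt n\rceil}.$$
Since $\eta$ is small, we have
$$\#\mathcal V_j\ge\Delta\,\varepsilon^{-1-\beta},\qquad d_w^2\ll T\varepsilon^{\kappa_1}\quad(w\in\mathcal V_j).\tag{8.1}$$

Every point of $\Gamma_m\backslash G$ can be written as $\Gamma_mh^{-1}A(\sqrt T)$, with $h$ in a fixed compact subset of $\{d_h>0,\ |y_h|\le1/10\}$. This follows from cocompactness and the finite set $F$ in the proof of Lemma 4. Write the target as $\Gamma_mh'$, with $h'$ in a fixed compact set. Since $A(\sqrt T)U(t)=U(t/T)A(\sqrt T)$, the orbit is within $O(\varepsilon)$ of the target at time $t$ precisely when some $B\in h\Gamma_mh'$ satisfies
$$Tx_B=t+O(\varepsilon),\qquad d_B=\sqrt T(1+O(\varepsilon)),\qquad y_B=O(\varepsilon).\tag{8.2}$$

Cover $\frac12\mathcal U$ by cubes of a grid of side $\rho=\varepsilon/n$. Keep only the cubes $Q$ containing a point $m_Q$ for which every horocycle segment of duration $\varepsilon^{-\kappa_1}$ is $\varepsilon$-dense. Almost every $m$ lies in such a cube for all small $\varepsilon$.

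Fix $Q$, $h$ and $h'$. For $w\in\bigcup_j\mathcal V_j$, use the segment starting at time $Tx_{hw}(m_Q)$. It provides $\gamma_w\in\Pi$ such that, at $m_Q$, the matrix $B_w=h\gamma_wh'$ satisfies the last two conditions of (8.2). By (8.1), it also satisfies $|x_{B_w}-x_{hw}|\ll d_w^{-2}$. Lemma 2 shows that the last two conditions of (8.2) persist on $2Q$. Thus, if we put
$$\theta_w(m)=x_{B_w}(m),$$
then $T\theta_w(m)$ is a visiting time, of size $O(T)$, for every $m\in2Q$.

By (3.3), the matrix $(hw)^{-1}B_w=w^{-1}\gamma_wh'$ has norm $O(\sqrt T/d_w)$ at $m_Q$. Its upper right entry is $d_{hw}d_{B_w}(\theta_w-x_{hw})$. Applying Lemma 2 to $w$, $\gamma_w$ and $w^{-1}\gamma_w$, we obtain
$$\theta_w=x_{hw}+O\big(d_w(m_Q)^{-2}\big)\tag{8.3}$$
on a complex ball of radius $c/n$ about $m_Q$.

Let $w=va$ and $w'=va'$ be two different words of $\bigcup_j\mathcal V_j$, with longest common prefix $v$. By (3.1),
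$$x_{hw}-x_{hw'}=\frac{x_a-x_{a'}}{d_{hv}^2(1+y_{hv}x_a)(1+y_{hv}x_{a'})}.$$
Here $|x_a-x_{a'}|\ge1/N$ at $m_Q$. The words $a,a'$ have at least $\sqrt n$ letters, so the errors in (8.3) are $O(d_v^{-2}N^{-\sqrt n/2})$. Consequently $\theta_w-\theta_{w'}$ is $O(d_v(m_Q)^{-2})$ on the complex ball, and at $m_Q$ we have
$$|\theta_w-\theta_{w'}|\asymp d_v^{-2},\qquad\nabla\log|\theta_w-\theta_{w'}|=-2\nabla\ell_v+O(1).\tag{8.4}$$
For large $n$, the last constant depends on the alphabets but not on $\nu$. We take $\nu$ larger than this constant.

### 8.2. Matching the times

Fix also $P,P'\in Y$. In the middle third of each interval $[3i\Delta,3(i+1)\Delta]$, choose a time $t_i$ at which $\phi_{t_i}(P)$ is within $\varepsilon$ of $P'$. Put
$$E=\bigcup_{i\in\mathbf Z}[t_i-\varepsilon,t_i+\varepsilon].$$
Call $(m,z)\in Q\times[-\rho,\rho]$ a *failure* if $T(z+\theta_w(m))\notin E$ for all $w\in\bigcup_j\mathcal V_j$.

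**Lemma 9.** *The failures form a proportion at most $n^{O(1)}\varepsilon^{\beta J}$ of $Q\times[-\rho,\rho]$.*

**Proof.** Put $p=2\varepsilon/(3\Delta)$ and $\Psi(x)=\mathbf 1_E(Tx)-p$. This function has a primitive bounded by $2\varepsilon/T$. On any interval of length at least $\rho$, the means of $|\Psi|$ and $\Psi^2$ are $O(p)$, since $\rho\ge\Delta/T$.

Let $\mathbf E$ denote integration against a smooth probability density at scale $\rho$, supported in the double of $Q\times[-\rho,\rho]$ and $\gg\rho^{-D-1}$ on that box. We shall prove that
$$\mathbf E\prod_{j=1}^J\Big(\sum_{w\in\mathcal V_j}\Psi(z+\theta_w)\Big)^2\le n^{O(1)}\prod_{j=1}^J(p\,\#\mathcal V_j).\tag{8.5}$$
At a failure, the $j$-th sum equals $-p\,\#\mathcal V_j$. Since $p\,\#\mathcal V_j\gg\varepsilon^{-\beta}$ by (8.1), the lemma follows from (8.5).

A term in the expansion of (8.5) is given by pairs $w_j,w_j'\in\mathcal V_j$. Let $I$ be the set of $j$ with $w_j\ne w_j'$. For $j\in I$, let $\delta_j$ be the value of $|\theta_{w_j'}-\theta_{w_j}|$ at $m_Q$. Consider the functions
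$$\Theta_j=z+\theta_{w_j}\quad(1\le j\le J),\qquad\sigma_j=(\theta_{w_j'}-\theta_{w_j})/\delta_j\quad(j\in I).$$
By Cauchy's estimates, their derivatives of order $l\ge1$ are $O(n^l)$. We claim that their Jacobian matrix at $m_Q$ has least singular value $\gg1$.

Put $\mathbf g_0=0$, $\mathbf g_j=\nabla\log|\theta_{w_j}-\theta_{w_{j+1}}|$ for $1\le j<J$, and $\mathbf g_J=-2\nabla\ell_{u_J}$. For $j\in I$, put $\mathbf g_j'=\nabla\log|\sigma_j|$. The common prefix of $w_j$ and $w_{j+1}$ is $u_j$. That of $w_j$ and $w_j'$ is $u_j$ followed by $r_j\ge\nu$ letters of $\mathcal A(M\mathbf e_{J+j})$. By (8.4), (4.1) and Lemma 4 (ii),
$$\pi(\mathbf g_j-\mathbf g_{j-1})=-2\nu\big(M\mathbf e_j+O(1)\big),\qquad\pi(\mathbf g_j'-\mathbf g_j)=-2r_j\big(M\mathbf e_{J+j}+O(1)\big),$$
with constants independent of $M$. For large $M$, the matrix formed by all the $\mathbf g_j$ with $j\ge1$ and all the $\mathbf g_j'$ thus has least singular value $\gg1$.

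Now the differential of $\Theta_j-\Theta_{j+1}$ is $\mathbf g_j$ times a factor of modulus $\asymp1$. That of $\sigma_j$ is $\pm\mathbf g_j'$. Finally, $\Theta_1$ has derivative $1$ in $z$ and bounded gradient in $m$. This proves the claim.

Complete these functions to a coordinate system by adding orthonormal linear forms along the kernel of their differential. Since $\rho$ is smaller than every negative power of $n$, the resulting map is a diffeomorphism on our box. Integrating out the added coordinates, we see that $(\Theta_j,\sigma_j)$ has a smooth joint density $f$. It is supported in a cube of side $O(n\rho)$, and
$$|\partial^\alpha f|\le n^{O(1)}\rho^{-J-\#I-|\alpha|}\qquad(|\alpha|\le J).$$

The term under study equals
$$\int f\,\prod_{j\notin I}\Psi(\Theta_j)^2\prod_{j\in I}\Psi(\Theta_j)\Psi(\Theta_j+\delta_j\sigma_j).$$
Integrate by parts once in each $\sigma_j$, and then take absolute values. The term has modulus at most
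$$n^{O(1)}p^J\prod_{j\in I}\frac\varepsilon{T\delta_j\rho}\le n^{O(1)}p^J\prod_{j\in I}\frac1{T\delta_j}.$$

For fixed $w_j$, at most $N^{n-r}$ words $w_j'$ share exactly the first $r$ of its $n$ free letters. For these words, (8.4) gives $1/\delta_j\ll N^r$. Hence $\sum_{w_j'\ne w_j}1/\delta_j\ll nN^n\le T$. Summing over all terms proves (8.5). ∎

### 8.3. Proof of Theorems 2 and 3

Let $(P,P',h,h')$ run over a net of mesh $T^{-3}$, which has $O(T^{6s+18})$ points. Remove $m$ from $Q$ if, for some point of the net, all the pairs $(m,z)$ with $|z|\le T^{-3}$ are failures. By Lemma 9, the proportion removed is at most
$$n^{O(1)}\,T^{6s+21}\varepsilon^{\beta J}.$$
We have $\beta J\ge g^{2/3}$ and $T\le\varepsilon^{-s-7}$. This proportion is therefore $O(\varepsilon)$ when $g$ is large in terms of $s$. By the Borel–Cantelli lemma, almost every $m$ is removed for only finitely many $\varepsilon$.

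Suppose that $m\in Q$ is not removed. For each point of the net, there are $w$ and $i$ with $|T\theta_w(m)-t_i|\le2\varepsilon$. By (8.2), the orbit of $\big(P,\Gamma_mh^{-1}A(\sqrt T)\big)$ is within $O(\varepsilon)$ of $(P',\Gamma_mh')$ at the time $t_i=O(T)$. Changing $(P,P',h,h')$ by $O(T^{-3})$ moves this orbit point and the target by $O(1/T)$. The conclusion thus holds for all starting points and all targets. We obtain
$$\kappa(Y\times\Gamma_m\backslash G)\le\kappa(Y)+1+\kappa_1+3\beta,$$
which proves Theorem 3.

For $r=1$, the upper bound of Theorem 2 is (7.1). For $r\ge2$, apply Theorem 3 inductively with $Y=\prod_{i<r}\Gamma_i\backslash G$ and $s=3r$. Right multiplication by $U(t)$ has Lipschitz constant $O(1+t^2)$, as required. The density exponent is a Borel function of the lattices, so Fubini's theorem completes the induction. The lower bound is the inequality $\kappa\ge\dim-1$ of Section 1. ∎
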